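\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{RHP}[thm]{Riemann--Hilbert Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PVI}{P$_{\rm VI}$}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Solvability of the Riemann--Hilbert Problem\\ for the Heun Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for arbitrary complex local exponents, which points of the Fricke cubic are monodromy data of the general Heun equation. A point with infinite braid orbit is realized by infinitely many Heun equations, unless the exponents lie in a regular 24-cell and the point lies in the compact real component, in which case it is realized by none. For a finite orbit we give the number of Heun equations by a closed formula. It follows that every solution of the sixth Painlev\'e equation that is neither algebraic nor of Riccati type has infinitely many poles, apart from an explicit family that has none.
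\end{abstract}

\section{Introduction}

We write the general Heun equation (GHE) as
\begin{equation}\label{GHE}
w''+\left(\frac{1-2\nu_1}{z}+\frac{1-2\nu_2}{z-x}+\frac{1-2\nu_3}{z-1}\right)w'
+\frac{\big((\nu_1+\nu_2+\nu_3-1)^2-\nu_4^2\big)z-q}{z(z-x)(z-1)}\,w=0,
\end{equation}
where $x\ne0,1$. Its exponent differences at $0,x,1,\infty$ are $2\nu_1,\dots,2\nu_4$. Once $\nu=(\nu_1,\dots,\nu_4)\in\C^4$ is fixed, two parameters remain, the position $x$ and the accessory parameter $q$. The monodromy data also form a surface, the Fricke cubic. The inverse monodromy problem asks for the pairs $(x,q)$ that correspond to a given point of this surface.

The problem is tied to the sixth Painlev\'e equation \PVI, which governs the isomonodromic deformations of \eqref{GHE} with one apparent singularity added \cite{F,JM}. Dubrovin and Kapaev \cite[Theorem~2.1]{DK} proved that at each pole of a solution of \PVI\ the associated linear system reduces to GHE, and they formulated a Riemann--Hilbert (RH) problem for the Heun functions; see also \cite{FIKN,LLNZ}. Xia, Xu and Zhao \cite{XXZ} then identified the set of all pairs $(x,q)$ with given monodromy with a set of poles. These results leave open whether the set is empty, that is, whether the RH problem is solvable for some $x$ and whether the transcendent has a pole at all.

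Partial answers are known. Guzzetti \cite{Guz} found poles accumulating at a critical point for a class of solutions with oscillatory asymptotics. Chen, Kuo and Lin \cite{CKL} found all pole-free solutions of the single equation \PVI$(\frac98,-\frac18,\frac18,\frac38)$. Eremenko, Gabrielov and Hinkkanen \cite{EGH} classified the solutions that omit all four values $0,1,x,\infty$. The analogues for punctured surfaces \cite{Gup,Nas} of the theorem of Gallo, Kapovich and Marden \cite{GKM} realize a given representation by a projective structure, but they do not prescribe the exponents.

In this paper we answer the question for all $\nu\in\C^4$ and all points of the Fricke cubic, and we count the solutions (Theorem~\ref{main}). We deduce which non-classical solutions of \PVI\ have poles (Corollary~\ref{cor:poles}). We also show that the finite orbits that fail to occur form a few explicit families and a finite sporadic set (Theorem~\ref{thm:finite}). An irreducible representation is determined by its traces, so for irreducible monodromy the answer concerns the representation itself. Reducible representations with the same traces, which correspond to Riccati solutions, are not distinguished here. The published results on which the proofs rely are stated in the Appendix as (A1)--(A6).

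\section{The Heun equation and the linear differential system for \PVI}

\subsection{Monodromy data}

Put $(z_1,\dots,z_4)=(0,x,1,\infty)$ and $P=z(z-x)(z-1)$. The substitution $w=z^{\nu_1}(z-x)^{\nu_2}(z-1)^{\nu_3}u$ identifies the equations \eqref{GHE} with the equations
\begin{equation}\label{normal}
P(Pu')'=Q(z)u,\qquad Q\in\C[z],\quad \deg Q\le4,
\end{equation}
that have exponents $\pm\nu_j$ at $z_1,z_2,z_3$ and $1\pm\nu_4$ at infinity. In particular the signs of the $\nu_j$ are immaterial. The monodromy matrices of \eqref{normal} lie in ${\rm SL}(2,\C)$ and satisfy
\[
M_1M_2M_3M_4=I,\qquad \Tr M_j=a_j:=2\cos2\pi\nu_j .
\]
The \emph{character} $\chi=(t_1,t_2,t_3)=(\Tr M_1M_2,\Tr M_2M_3,\Tr M_1M_3)$ of such a quadruple lies on the Fricke cubic
\begin{gather*}
S_\nu\colon\quad t_1t_2t_3+t_1^2+t_2^2+t_3^2-\omega_1t_1-\omega_2t_2-\omega_3t_3+\omega_4=0,\\
\omega_1=a_1a_2+a_3a_4,\qquad \omega_2=a_2a_3+a_1a_4,\qquad \omega_3=a_1a_3+a_2a_4,\\
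\omega_4=a_1a_2a_3a_4+a_1^2+a_2^2+a_3^2+a_4^2-4 .
\end{gather*}
The point $\chi$ is smooth if and only if the quadruple is irreducible and no $M_j$ is scalar (A1).

For $\{i,j,k\}=\{1,2,3\}$ let $\iota_i$ be the involution $t_i\mapsto\omega_i-t_i-t_jt_k$ of $S_\nu$. Up to inversion, $g_i=\iota_j\iota_k$ is the action of the Dehn twist about the loop with trace $t_i$. Let $\Gamma^*$ be generated by the $\iota_i$ and $\Gamma$ by the $g_i$. Since $\iota_i$ fixes a point exactly when the $i$th partial derivative of the cubic vanishes there, the fixed points of $\Gamma$ are the singular points.

Let $\HH$ be the universal cover of $\C\setminus\{0,1\}$; its points are also denoted by $x$. A point of $\HH$ fixes the generating loops, so we get a holomorphic monodromy map
\[
\Phi_\nu\colon\HH\times\C\to S_\nu,\qquad (x,q)\mapsto\chi .
\]
The deck transformations correspond under $\Phi_\nu$ to the action of $\Gamma$. For a $\Gamma$-orbit $O\subset S_\nu$, let $N(\nu,O)$ be the number of pairs $(x,q)\in(\C\setminus\{0,1\})\times\C$ whose monodromy lies in $O$. We call $O$ and its points \emph{omitted} if $N(\nu,O)=0$.

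\subsection{The image of the monodromy map}

Let $\ip{\cdot}{\cdot}$ be the standard bilinear form on $\C^4$ and $e_j$ the standard basis. The vectors $\pm2e_j$ and $(\pm1,\pm1,\pm1,\pm1)$ form a root system $R$ of type $D_4$. Its Weyl group $W$ satisfies $S_{w\nu}=S_\nu$. Define
\[
\Pi=\{\nu\in\R^4\colon |\ip r\nu|\le1\ \text{for all } r\in R\}
=\Big\{\nu\in\R^4\colon \max_j|\nu_j|\le\tfrac12,\ \sum_j|\nu_j|\le1\Big\}.
\]
This is a regular 24-cell. Let $K_\nu$ be the set of smooth points of $S_\nu$ that, for some $w\in W$, are characters of ${\rm SU}(2)$-quadruples with exponents $w\nu$. It is empty unless $\nu$ is real. When nonempty, it is the bounded component of the smooth real locus of $S_\nu$ \cite{BG,CL}.

The group $W$ permutes, up to sign, each of the sets
\[
B_1=\{e_1\pm e_2,\ e_3\pm e_4\},\qquad B_2=\{e_2\pm e_3,\ e_1\pm e_4\},\qquad B_3=\{e_1\pm e_3,\ e_2\pm e_4\}.
\]
We call $b\in B_i$ \emph{critical} for $\chi$ if $t_i=2\cos2\pi\ip b\nu$. For example, $M_1$ and $M_2$ have a common eigenvector if and only if one of $e_1\pm e_2$ is critical. To a smooth point $\chi$ with finite orbit we attach three numbers $\mu_i(\chi)$:
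\begin{itemize}
\item if $g_i\chi\ne\chi$, then $\mu_i\in(0,\frac12)$ is defined by $t_i=2\cos2\pi\mu_i$;
\item if $g_i\chi=\chi$, then $\mu_i=\ip b\nu$, where $b\in B_i$ is critical and $|\ip b\nu|$ is as large as possible.
\end{itemize}
We show in Section~\ref{sec:asym} that this determines $\mu_i^2$.

To a singular point $\chi$ we attach a nonempty set $R(\chi)\subset R$. It contains $\pm2e_j$ if $\chi$ is the character of a quadruple with $M_j$ scalar. It contains $\varepsilon\in\{\pm1\}^4$ if the matrices $M_j=e^{2\pi i\varepsilon_j\nu_j\sigma_3}$ have product $I$ and character $\chi$. Here $\sigma_3={\rm diag}(1,-1)$, and below $\sigma_+$, $\sigma_-$ are the upper and lower nilpotent matrix units.

\begin{thm}\label{main}
Let $\nu\in\C^4$, $\chi\in S_\nu$ and $O=\Gamma\chi$.
\begin{enumerate}
\item[$1)$] If $\nu\in\Pi$ and $\chi\in K_\nu$, then $N(\nu,O)=0$. In every other case in which $O$ is infinite, $N(\nu,O)=\infty$.
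\item[$2)$] If $O$ consists of $d<\infty$ smooth points, then
\begin{equation}\label{count}
N(\nu,O)=d\,\ip\nu\nu-\sum_{\chi'\in O}\ \sum_{i=1}^3\mu_i(\chi')^2 .
\end{equation}
\item[$3)$] If $\chi$ is singular, then $N(\nu,O)=0$ when $\ip r\nu=0$ for all $r\in R(\chi)$, and $N(\nu,O)=\infty$ otherwise.
\end{enumerate}
\end{thm}

\begin{rem}
For unbounded orbits, part 1 rests on the mechanism behind the poles found in \cite{Guz}, which goes back to Jimbo's asymptotic formula \cite{J}. For bounded orbits we combine the density theorem of Cantat and Loray \cite{CL} with the spherical metrics of Mondello and Panov \cite{MP}. Formula \eqref{count} is modelled on Dahmen's count of Lam\'e equations with finite dihedral monodromy \cite{Dah}, which concerns the Cayley cubic. Part 3 is a reformulation of classical facts and is included to complete the description.
\end{rem}

The proof occupies Sections~\ref{sec:asym} and~\ref{sec:proof}. We first recall the link with \PVI\ in a form that allows resonant exponents.

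\subsection{Riemann--Hilbert problem and the tau function}

Let $\chi$ be smooth, and choose the signs so that $\operatorname{Re}\nu_j\ge0$. Put $\xi_j=z-z_j$ for $j\le3$ and $\xi_4=1/z$. Write $M_j=C_j^{-1}e^{2\pi i\nu_j\sigma_3}e^{2\pi iN_j}C_j$, where $N_j=0$ if $2\nu_j\notin\Z$, and $N_j$ is a nonzero multiple of $\sigma_+$ otherwise.

\begin{RHP}\label{rhp}
Given $x\in\HH$, find an invertible multivalued holomorphic matrix $\Psi(z)$ on $\C\setminus\{0,x,1\}$ such that
\begin{enumerate}
\item[$1)$] $\Psi$ has the monodromy matrices $M_1,\dots,M_4$;
\item[$2)$] $\Psi C_j^{-1}\xi_j^{-N_j}\xi_j^{-\nu_j\sigma_3}$ is holomorphic and invertible at $z_j$, $j=1,\dots,4$.
\end{enumerate}
\end{RHP}

These data define a holomorphic bundle $E=E_\nu(x,\chi)$ on $\mathbb P^1$ with a logarithmic connection and trivial determinant. The problem is solvable if and only if $E$ is trivial. Since no $M_j$ is scalar, Levelt's normal form shows that a logarithmic extension of the local system is determined by its exponents. Thus $E$ is the only one with exponents $\pm\nu_j$.

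\begin{prop}\label{prop:heun}
The bundle $E$ is trivial or isomorphic to $\OO(1)\oplus\OO(-1)$. The second case occurs if and only if $\Phi_\nu(x,q)=\chi$ for some $q$, and this $q$ is unique.
\end{prop}

\begin{proof}
Let $E=\OO(k)\oplus\OO(-k)$ with $k\ge1$. In a splitting frame, flat sections satisfy
\[
PY'=\begin{pmatrix}a&b\\c&-a\end{pmatrix}Y
\]
with polynomial entries, where $\deg a\le2$, $\deg b\le2+2k$ and $\deg c\le2-2k$. Irreducibility gives $c\ne0$, so $k=1$ and $c$ is constant. Then $u=Y_2$ satisfies \eqref{normal} with $Q=a^2+bc-Pa'$ and the required exponents. The subbundle $\OO(1)$ is unique, so $Y_2$ is determined up to a constant factor and $Q$ is unique. Conversely, $Y=(Pu',u)^{\rm T}$ turns \eqref{normal} into a logarithmic connection on $\OO(1)\oplus\OO(-1)$ with exponents $\pm\nu_j$.
\end{proof}

Where $E$ is trivial, we have the Fuchsian system
\begin{equation}\label{system}
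\Psi'=A(z)\Psi,\qquad A(z)=\frac{A_1}{z}+\frac{A_2}{z-x}+\frac{A_3}{z-1}.
\end{equation}
Put
\begin{gather*}
H_1=\tfrac12\Tr(A_1+A_2)^2,\qquad H_2=\tfrac12\Tr(A_2+A_3)^2,\qquad H_3=\tfrac12\Tr(A_1+A_3)^2,\\
\Omega=H_1\frac{\dd x}{x}+H_2\frac{\dd x}{x-1}.
\end{gather*}
The eigenvalues of $A_1+A_2+A_3$ are $\pm\nu_4$, whence
\begin{equation}\label{sumH}
H_1+H_2+H_3=\ip\nu\nu .
\end{equation}

\begin{prop}\label{prop:tau}
For smooth $\chi$ there is a holomorphic function $\tau_\nu\not\equiv0$ on $\HH$ with $\dd\log\tau_\nu=\Omega$. Its zeros are simple, they are exactly the points where $E$ is nontrivial, and they do not change when $\nu$ is replaced by $w\nu$, $w\in W$. The map $\Phi_\nu$ is open over the smooth part of $S_\nu$.
\end{prop}

\begin{proof}
The bundles $E_\nu(x,\chi)$ form a bundle on $\mathbb P^1\times\HH$ with a flat connection, logarithmic along the divisors $z=z_j$. Suppose they are all nontrivial (cf.\ \cite{Heu}). The subbundles $\OO(1)$ then form a line subbundle $L$. The connection induces a logarithmic 1-form with values in ${\rm Hom}(L,E/L)$, whose restriction to each fibre is the nowhere vanishing section $c$ above. Its kernel is therefore spanned by a logarithmic vector field $\partial_x+v\partial_z$. For fixed $x$, the field $v\partial_z$ is holomorphic on $\mathbb P^1$ and vanishes at $0,1,\infty$, while $v=1$ at $z=x$. This is impossible. Hence $E$ is trivial for some $x$, and (A5) provides $\tau_\nu$ with the stated zero set.

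To find the order of the zeros, put $u_{jk}=\Tr A_jA_k$ and $h=(x-1)u_{12}+xu_{23}$. The Schlesinger equations give $h'=u_{12}+u_{23}$ and $x(x-1)h''=-\Tr A_1[A_2,A_3]$. This yields the $\sigma$-form of \PVI,
\[
\big(x(x-1)h''\big)^2=-2\det(u_{jk})_{j,k=1}^3,
\]
in which $u_{jj}=2\nu_j^2$, $u_{12}=xh'-h$, $u_{23}=h-(x-1)h'$ and $u_{13}={\rm const}-h'$. At a zero $x_0$ of order $m$ we have $h\sim mx_0(x_0-1)/(x-x_0)$. The terms of order $(x-x_0)^{-6}$ give $m^2=m^3$, so $m=1$.

By (A6), $\Omega$ is $W$-invariant for generic $(\nu,\chi)$. The bundle $E$ depends holomorphically on $(\nu,\chi)$ as long as $\chi$ is smooth: near a resonant value $2\nu_j=k$ one uses the local model $\xi_j^{k\sigma_3/2}\xi_j^{T}$ with $T$ upper triangular. So the $H_i$ are continuous in $(\nu,\chi)$ wherever $E$ is trivial, and the invariance holds for all $\nu$ and all smooth $\chi$.

Finally, the fibres of $\Phi_\nu$ over smooth points are discrete, and a holomorphic map of complex surfaces with discrete fibres is open.
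\end{proof}

Thus, for smooth $\chi$, the number $N(\nu,\Gamma\chi)$ counts the zeros of $\tau_\nu$ modulo the stabilizer of $\chi$, and it is $W$-invariant.

\subsection{Movable poles of \PVI}

Put $\delta=\nu_4$, and suppose that $\delta\ne0$ and $A_1+A_2+A_3=-\delta\sigma_3$ in \eqref{system}. The zero $y(x)$ of the entry $A_{12}(z)$ solves \PVI\ with the standard parameters \cite{JM}
\[
\Big(2\big(\delta-\tfrac12\big)^2,\ -2\nu_1^2,\ 2\nu_3^2,\ \tfrac12-2\nu_2^2\Big).
\]
The value $\delta=0$ gives the same equation as $\delta=1$. Every solution that is not of Riccati type arises in this way from a smooth point $\chi$ \cite{IIS2}, and it is algebraic exactly when $\Gamma\chi$ is finite \cite{Iw}. The next statement is the correspondence of \cite{DK,XXZ}, with resonant exponents allowed.

\begin{prop}\label{prop:poles}
The poles of $y$ on $\HH$ are the zeros of $\tau_\nu\,\tau_{\nu-e_4}$.
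\end{prop}

\begin{proof}
Let $E^\flat$ be the logarithmic extension with exponents $\pm\nu_j$ at the finite points and $(\delta-1,-\delta)$ at infinity. It has degree $-1$. The degree count of Proposition~\ref{prop:heun} shows that $E^\flat=L\oplus\OO(-1)$ with $L=\OO$, and that the off-diagonal entry of the connection out of $L$ is a nonzero section of $\OO(1)$. Where $E_\nu$ is trivial, $L$ is spanned by $(0,1)^{\rm T}$ and the zero of this section is $y$. By continuity it is $y$ for every $x$. So $y=\infty$ if and only if the fibre $L_\infty$ is an eigenline of the residue of $E^\flat$ at infinity.

Allowing a simple pole along an eigenline raises the corresponding exponent by one. This produces $E_\nu$ for the eigenvalue $\delta-1$ and $E_{\nu-e_4}$ for the eigenvalue $-\delta$. The new bundle contains $\OO(1)$ if and only if the chosen eigenline is $L_\infty$.
\end{proof}

Both $\nu$ and $\nu-e_4$ lie in $\Pi$ only if $\delta=\frac12$, and then they differ by a sign change. Theorem~\ref{main} therefore gives the following.

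\begin{cor}\label{cor:poles}
Let $y$ be a solution of {\rm \PVI} that is neither algebraic nor of Riccati type, with monodromy $\chi$. If
\[
\delta=\tfrac12,\qquad \nu_1,\nu_2,\nu_3\in\R,\qquad |\nu_1|+|\nu_2|+|\nu_3|\le\tfrac12,\qquad \chi\in K_\nu,
\]
then $y$ is holomorphic on $\HH$. In every other case, in particular whenever the first parameter of {\rm \PVI} is nonzero, $y$ has infinitely many poles on its Riemann surface.
\end{cor}

For $\nu_1=\nu_2=\nu_3=0$ the exceptions are Picard's solutions with real constants, as in \cite{EGH}. For algebraic solutions that are not of Riccati type, the poles over $\C\setminus\{0,1\}$ are counted by \eqref{count}.

\section{Riemann--Hilbert problem as $x\to0$}\label{sec:asym}

Throughout this section $\chi$ is smooth and $M=M_1M_2$. We work on the part of $\HH$ over $0<|x|<\frac14$ on which $M$ is the monodromy along $|z|=\frac12$, with coordinate $\log x$. We prove two statements.

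\begin{prop}\label{prop:lox}
If $t_1\notin[-2,2]$ and no $b\in B_1$ is critical, then $\tau_\nu$ has a sequence of zeros with $x\to0$.
\end{prop}

\begin{prop}\label{prop:cusp}
If $\Gamma\chi$ is finite, then $\mu_1(\chi)^2$ is well defined, and $H_1\to\mu_1(\chi)^2$ and $xH_2\to0$ as $x\to0$.
\end{prop}

M\"obius transformations permuting the $z_j$ carry both statements to $x=1$ and $x=\infty$, with the index 1 replaced by 2 and 3 respectively.

\subsection{Reduction to problems with three singular points}\label{ss:glue}

We glue two hypergeometric solutions, as in \cite{J,GL}. Consider first a logarithmic connection of rank two with trivial determinant and three singular points. If its bundle is $\OO(k)\oplus\OO(-k)$ with $k\ge1$, then the entry $c$ is a section of $\OO(1-2k)$ and vanishes. Hence:
\begin{equation}\label{three}
\text{the bundle is trivial unless it has an invariant line subbundle of positive degree.}
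\end{equation}
The degree of an invariant line subbundle is the sum of the exponents of its flat section.

Suppose that $\Psi_{\rm in}$ satisfies the conditions of RH Problem~\ref{rhp} in $|z|<1$, that $\Psi_{\rm out}$ satisfies them in $|z|>|x|$, and that near $|z|=\frac12$
\[
\Psi_{\rm in}=G(z,x)Z(z),\qquad \Psi_{\rm out}=F(z)Z(z).
\]
Here $Z$ has monodromy $M$ and a logarithmic singularity at $0$ with exponents $\pm\mu$, and $F$ is independent of $x$, holomorphic and invertible in $|z|<1$. Then $E$ is the bundle with transition matrix
\[
J=FGF^{-1}\qquad\text{on } |z|=\tfrac12 .
\]

Assume that $G\to I$ as $x\to0$. By the small norm theorem, $E$ is trivial for small $x$, and $A(z)\to\Psi_{\rm out}'\Psi_{\rm out}^{-1}$ uniformly on $|z|=\frac34$. Comparing Laurent coefficients, we see that $A_1+A_2$ tends to a matrix with eigenvalues $\pm\mu$, that $xA_2\to0$, and that $A_3$ has a limit. Thus
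\begin{equation}\label{limit}
G\to I\quad\Longrightarrow\quad H_1\to\mu^2,\quad xH_2\to0 .
\end{equation}

Now let $t_1=2\cos2\pi\mu\ne\pm2$, with no $b\in B_1$ critical. Conjugate so that $M=e^{2\pi i\mu\sigma_3}$, and take $Z=z^{\mu\sigma_3}$. Both pairs $(M_1,M_2)$ and $(M_3,M_4)$ are irreducible. By \eqref{three} we get $\Psi_{\rm out}$ with $F=I+F_1z+\cdots$. We also get a solution $\hat G(1/\zeta)\zeta^{\mu\sigma_3}$ with singular points $\zeta=0,1,\infty$ and monodromy $M_1$, $M_2$, where $\hat G(s)=I+G_1s+\cdots$. Substituting $\zeta=z/x$ and multiplying on the left by $x^{\mu\sigma_3}$ gives $\Psi_{\rm in}$, with
\begin{equation}\label{G}
G=x^{\mu\sigma_3}\hat G(x/z)\,x^{-\mu\sigma_3}.
\end{equation}
The $(1,2)$ entry of the residue of the outer system at $z=1$ is $(2\mu-1)(F_1)_{12}$. The $(2,1)$ entry of the residue of the inner system at $\zeta=1$ is $(2\mu-1)(G_1)_{21}$. Neither system is triangular, so
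\begin{equation}\label{nonzero}
(F_1)_{12}\,(G_1)_{21}\ne0 .
\end{equation}

\subsection{$t_1\notin[-2,2]$ (loxodromic case)}

Here $\mu\notin\R$. Put $v=x^{1-2\mu}$. The off-diagonal entries of \eqref{G} are $vx^{-1}\hat G_{21}(x/z)$ and $xv^{-1}\hat G_{12}(x/z)$. So $J$ is a holomorphic function of two independent variables $(x,v)$, for $|x|<\frac14$ and $v\ne0$. At $x=0$,
\[
J=I+cz^{-1}F\sigma_-F^{-1},\qquad c=v\,(G_1)_{21}.
\]
The bundle is nontrivial if and only if there is a nonzero vector $Y$, holomorphic for $|z|\ge\frac12$ and vanishing at infinity, such that $JY$ extends holomorphically to the disc. At $x=0$, applying $J^{-1}=I-cz^{-1}F\sigma_-F^{-1}$ shows that $Y$ must be a multiple of $(0,1/z)^{\rm T}$. The principal part of $JY$ at $0$ is then $(1-c(F_1)_{12})Y$. By \eqref{nonzero}, the bundle at $x=0$ is nontrivial for exactly one value $v_0\ne0$.

By the analytic Fredholm theorem, near $(0,v_0)$ the nontrivial bundles form the zero set of a holomorphic function $\Delta(x,v)$. Put $\ell_n=(\log v_0+2\pi in)/(1-2\mu)$. As $\mu\notin\R$, we have $\operatorname{Re}\ell_n\to-\infty$ when $n$ tends to one of $\pm\infty$. The functions
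\[
s\mapsto\Delta\big(e^{\ell_n+s},\,v_0e^{(1-2\mu)s}\big)
\]
then converge uniformly near $s=0$ to a function with an isolated zero at $s=0$. By Hurwitz's theorem, $\tau_\nu$ has zeros at $\log x=\ell_n+o(1)$. This proves Proposition~\ref{prop:lox}.

\subsection{$\Gamma\chi$ finite and $g_1\chi\ne\chi$ (elliptic case)}\label{ss:ell}

The twist $g_1$ conjugates $M_1,M_2$ by $M^{\pm1}$ and leaves $M_3,M_4$ unchanged. If one of the two pairs commutes, then it commutes with $M$, and $g_1\chi=\chi$. If neither commutes, then both have scalar centralizers and $M\ne\pm I$. In that case $g_1^n\chi=\chi$ holds exactly when $M^n=\pm I$. So $g_1\chi=\chi$ if and only if one of the pairs commutes. In the present case $M$ is a nonscalar matrix of finite order, and $t_1=2\cos2\pi\mu$ with $0<\mu<\frac12$. The $g_1$-cycle of $\chi$ has length two only if $t_1=0$.

We claim that no $b\in B_1$ is critical. Otherwise \eqref{conic} shows that the section of $S_\nu$ by the plane $t_1={\rm const}$ is a pair of lines. Their intersection point is fixed by $\iota_2$ and $\iota_3$, so it is not $\chi$. If $|\Gamma^*\chi|>4$, then $\chi$ and the $\omega_i$ are real by (A2). The left side of \eqref{conic} is then a positive definite form, and $\chi$ is the intersection point, a contradiction. If $|\Gamma^*\chi|\le4$, note that $\iota_2$ and $\iota_3$ exchange the two lines, while $g_1$ preserves each of them and moves $\chi$. So $\Gamma^*\chi$ contains four points with the same $t_1$. None of the orbits II--IV in (A3) does. The claim follows.

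Thus \eqref{G} applies. It gives $G=I+O(|x|^{1-2\mu})$, and \eqref{limit} proves Proposition~\ref{prop:cusp} in this case.

\subsection{$g_1\chi=\chi$ (commuting case)}

The change of variable $z\mapsto x/z$ exchanges the two pairs and preserves $H_1$ and $H_2$. So we may assume that $M_1$ and $M_2$ commute. After a conjugation we can take
\[
\Psi_{\rm in}=z^{D_1}(z-x)^{D_2}z^{N_1}(z-x)^{N_2}.
\]
If $M_1,M_2$ are diagonal, then $D_j=\pm\nu_j\sigma_3$ and $N_j=0$. Otherwise both are unipotent up to sign, $D_j=\nu_j\sigma_3$ with $\nu_j\ge0$, and $N_j\in\C\sigma_+$. Write $D_1+D_2=\mu\sigma_3$. In the diagonal case exactly one of $e_1\pm e_2$ is critical, and its value on $\nu$ is $\pm\mu$. In the unipotent case both are critical, and $\mu=\nu_1+\nu_2$ is the value of larger modulus. With $Z=z^{\mu\sigma_3}z^{N_1+N_2}$ we have
\[
G=z^{\mu\sigma_3}(1-x/z)^{D_2}(1-x/z)^{N_2}z^{-\mu\sigma_3}\to I .
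\]
It remains to construct $\Psi_{\rm out}$ with the local model $Z$ at $0$, and to identify $\mu^2$ with $\mu_1(\chi)^2$.

Let $M$ be nonscalar. A common eigenvector of $M_3,M_4$ would be an eigenvector of $M$, and hence of $M_1$ and $M_2$. So $(M_3,M_4)$ is irreducible. Then $\Psi_{\rm out}$ exists by \eqref{three}, neither of $e_3\pm e_4$ is critical, and $\mu_1(\chi)^2=\mu^2$.

Let $M$ be scalar. Then $M_3,M_4$ also commute and define a number $\mu'$ in the same way. All critical values lie in $\frac12\Z$. Exchanging the pairs if necessary, we assume $|\mu|\ge|\mu'|$, so that $\mu_1(\chi)^2=\mu^2$. Here $Z=z^{\mu\sigma_3}$. By irreducibility, a line invariant under $M_3,M_4$ is not an eigenline of $M_1$. Its flat section therefore has exponent $-|\mu|$ at $0$, while its exponents at $1$ and $\infty$ add up to $\pm\mu'$. The degree of the line is $-|\mu|\pm\mu'\le0$, and $\Psi_{\rm out}$ exists by \eqref{three}.

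In both cases \eqref{limit} completes the proof of Proposition~\ref{prop:cusp}.

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

We treat the types of orbits one at a time.

\subsection{Unbounded orbits}

Some coordinate $t_i$ is unbounded on $O$. So $O$ contains a point at which $t_i$ lies outside $[-2,2]$ and differs from the four numbers $2\cos2\pi\ip b\nu$, $b\in B_i$. Proposition~\ref{prop:lox} gives Heun equations with monodromy in $O$ for infinitely many values of $x$.

\subsection{Bounded infinite orbits and the set $K_\nu$}

By (A2), every bounded infinite orbit lies in $K_\nu$. Let $\chi\in K_\nu$. Since $N$ and $\Pi$ are $W$-invariant, we may assume that $\chi$ is the character of an ${\rm SU}(2)$-quadruple with exponents $\nu$. The $M_j$ are nonscalar, so $\theta_j=2|\nu_j|\notin\Z$.

Suppose that $\chi$ is the monodromy of \eqref{normal}. Pull back the round metric by the ratio of two solutions with unitary monodromy. We get a metric of curvature one with cone angles $2\pi\theta_j$, whose area is $2\pi(\sum\theta_j-2)$ by the Gauss--Bonnet formula. Hence $\sum|\nu_j|>1$ and $\nu\notin\Pi$. This proves the first assertion of part 1.

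Now let $\nu\notin\Pi$ and let $O$ be infinite. The matrices $-M_j$ do not all commute, so \eqref{MPineq} holds by (A4). We also have $\sum\theta_j>2$. Indeed, otherwise $\nu\notin\Pi$ forces, say, $\theta_4>1$, and $m=(-1,-1,-1,0)$ violates \eqref{MPineq}.

By (A4) there is a spherical metric with cone angles $2\pi\theta_j$ and non-coaxial holonomy. The Schwarzian derivative of its developing map defines an equation \eqref{normal} with irreducible unitary monodromy. Its character $\chi_0=\Phi_\nu(x_0,q_0)$ is smooth.

The unitary characters form a compact set. They are also open in the smooth real locus, because an irreducible representation with real character preserves a Hermitian form whose signature is locally constant. So $\chi_0$ lies in a bounded component of that locus, and by (A2) it is an accumulation point of $\Gamma^*\chi$.

Choose a neighbourhood of $(x_0,q_0)$ disjoint from its translates by the deck group. Its image is open by Proposition~\ref{prop:tau}, so it contains infinitely many points of $\Gamma^*\chi=O\cup\iota_1O$. Thus $N(\nu,O)+N(\nu,\iota_1O)=\infty$. The map $(x,q)\mapsto(\bar x,\bar q)$ changes a real character by an orientation-reversing mapping class, that is, by an odd word in the $\iota_i$. Hence $N(\nu,O)=N(\nu,\iota_1O)=\infty$.

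\subsection{Finite orbits of smooth points}

The quotient of $\HH$ by the stabilizer of $\chi$ is a $d$-sheeted covering of $\C\setminus\{0,1\}$. Let $X$ be its compactification. The points of $X$ over $0$, $1$, $\infty$ correspond to the cycles of $g_1$, $g_2$, $g_3$ in $O$, and the ramification indices are the lengths of the cycles. The form $\Omega$ descends to $X$. By Proposition~\ref{prop:tau}, its poles over $\C\setminus\{0,1\}$ are simple, have residue one, and number $N(\nu,O)$.

Proposition~\ref{prop:cusp} and \eqref{sumH} give
\begin{gather*}
\Omega=\big(\mu_1^2+o(1)\big)\frac{\dd x}{x}\quad(x\to0),\qquad
\Omega=\big(\mu_2^2+o(1)\big)\frac{\dd x}{x-1}\quad(x\to1),\\
\Omega=\Big(H_1+H_2+\frac{H_2}{x-1}\Big)\frac{\dd x}{x}=\big(\ip\nu\nu-\mu_3^2+o(1)\big)\frac{\dd x}{x}\quad(x\to\infty).
\end{gather*}
So $\Omega$ is meromorphic on $X$. Its residues over $0$, $1$, $\infty$ add up to $\sum_O\mu_1^2$, $\sum_O\mu_2^2$ and $\sum_O\mu_3^2-d\ip\nu\nu$ respectively. The residue theorem gives \eqref{count}.

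\subsection{Singular points}

Suppose that the singular point $\chi$ is the monodromy of \eqref{normal}. If some $M_j$ is scalar, then $\nu_j\ne0$, since equal exponents force a logarithm. Otherwise the monodromy is reducible, and there is a solution $u=p(z)\prod_{j\le3}(z-z_j)^{\varepsilon_j\nu_j}$ with $p$ a polynomial and $\varepsilon_j=\pm1$. Its exponent at infinity is $1+\varepsilon_4\nu_4$ with $\varepsilon_4=\pm1$. Then $\varepsilon\in R(\chi)$ and $\ip\varepsilon\nu=-1-\deg p\ne0$.

Conversely, let $2e_j\in R(\chi)$ and $\nu_j\ne0$. For each $x$, the absence of a logarithm at $z_j$ is a polynomial equation of degree $|2\nu_j|$ in $q$, so it has a root. For this $q$ the matrix $M_j$ is scalar. The character is then determined by the traces of the other three matrices, so it equals $\chi$.

Finally, let $\varepsilon\in R(\chi)\cap\{\pm1\}^4$ and $\ip\varepsilon\nu\ne0$. After sign changes, $\varepsilon=(1,1,1,1)$ and $\sum\nu_j=n+1$ with an integer $n\ge0$. Then $-n$ is an exponent of \eqref{GHE} at infinity. The operator in \eqref{GHE}, multiplied by $P$, preserves the polynomials of degree at most $n$, and $q$ enters it as an eigenvalue. So for each $x$ some $q$ gives a polynomial solution, and the character is $\chi$.

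This completes the proof of Theorem~\ref{main}.

\section{Omitted finite orbits}

Formula \eqref{count} decides whether a given finite orbit is omitted. We now describe where it vanishes. Call a finite orbit $O$ of smooth points \emph{short} if $|\Gamma^*O|\le4$, and \emph{long} otherwise.

\begin{thm}\label{thm:finite}
$1)$ If a short orbit of length $d$ is omitted, then, up to $W$ and permutations of the coordinates, $\nu$ has one of the following forms with $\xi,\eta\in\C$:
\begin{align*}
d=2\colon\quad&(\xi,\eta,\tfrac14,\tfrac14);\\
d=3\colon\quad&(\xi,\xi,2\xi,\tfrac13),\quad(\xi,\xi,2\xi+\tfrac12,\tfrac16),\quad(\xi,\xi+\tfrac12,2\xi+\tfrac12,\tfrac13),\quad(\xi,\xi+\tfrac12,2\xi,\tfrac16);\\
d=4\colon\quad&(\xi,\xi,\xi,\tfrac14),\quad(\xi,\xi,\xi+\tfrac12,\tfrac14).
\end{align*}
Conversely, for each of these $\nu$ the corresponding orbit is omitted, unless it collapses to a singular point.

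$2)$ Apart from the case $\nu\in\Pi$, $O\subset K_\nu$, there are only finitely many pairs $(\nu,O)$ with $O$ long and omitted. For all of them $\nu\in\Q^4$.
\end{thm}

We do not tabulate the finite set in part 2. Together with Theorem~\ref{main}, Theorem~\ref{thm:finite} shows that $\Phi_\nu$ omits only finitely many points when $\nu\notin\Pi$. It also shows that $\Phi_\nu$ is surjective unless $\nu$ lies in $\Pi$, on one of the twelve hyperplanes $\ip r\nu=0$, on one of the planes and lines above, or in a finite set.

\subsection{Short orbits}

We use the list (A3). Both points of orbit II are fixed by $g_1$. They have different $t_1$, so after applying $W$ we may assume that their numbers $\mu_1$ are $\nu_1\pm\nu_2$. The equations $\omega_1=t+t'$ and $\omega_4=tt'$ then give $a_3=a_4=0$, that is, $\nu_3,\nu_4\in\frac14+\frac12\Z$. All $\mu_2$ and $\mu_3$ equal $\frac14$, so
\[
N=2\nu_3^2+2\nu_4^2-\tfrac14 .
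\]
This vanishes exactly when $|\nu_3|=|\nu_4|=\frac14$.

Orbit III lies on $S_{\nu^0}$ for $\nu^0=(\xi,\xi,2\xi,\frac13)$ and $\omega=2\cos6\pi\xi$. The twists $g_2$ and $g_3$ each fix one of its points, with critical vectors $b_2=e_2+e_3$ and $b_3=e_1+e_3$. Orbit IV lies on $S_{\nu^0}$ for $\nu^0=(\xi,\xi,\xi,\frac14)$ and $\omega=4\cos^22\pi\xi$. Each $g_i$ fixes one of its points, with critical vectors $b_1=e_1+e_2$, $b_2$, $b_3$.

By (A1) we may assume that $\nu=\nu^0+m/2$ with $m\in\Z^4$ and $\sum m_j$ even. The coordinates $t_1,t_2,t_3$ of the orbit are then multiplied by $(-1)^{m_1+m_2}$, $(-1)^{m_2+m_3}$, $(-1)^{m_1+m_3}$. Let $N_0$ be the right side of \eqref{count} computed with $\mu_i=\ip{b_i}\nu$ at the fixed points. Then $0\le N\le N_0$.

We can arrange that $N=N_0$. If several vectors of $B_i$ are critical at a fixed point, then their values lie in $\frac12\Z$. Together with their negatives they form one orbit of the group $W_\nu$ generated by the reflections in the roots with $\ip r\nu\in\Z$. This group preserves the coset $\nu+\Lambda$, with $\Lambda$ as in (A1). No reflecting hyperplane separates two of $b_1,b_2,b_3$, so they lie in a common closed Weyl chamber. Replace $\nu$ by the point of $W_\nu\nu$ that is dominant for the corresponding positive roots of $W_\nu$. Then each $\ip{b_i}\nu$ is the largest critical value, as required.

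For orbit III, put $u=\nu_1-\nu_2$ and $v=\nu_1+\nu_2-\nu_3$. Then $u,v\in\frac12\Z$, $\nu_4=\frac13+\frac12m_4$ and $2v\equiv m_4 \pmod 2$. We find
\[
N_0=(u^2-\epsilon)+\big(v^2+3\nu_4^2-\tfrac13\big),
\]
where $\epsilon=0$ if $u\in\Z$ and $\epsilon=\frac14$ otherwise. Both terms are nonnegative. They vanish exactly when $|u|\le\frac12$ and $(v,\nu_4)$ is $(0,\frac13)$ or $(\pm\frac12,-\frac16)$.

For orbit IV,
\[
N_0=\big(4\nu_4^2-\tfrac14\big)+\Big(\sum_{j<k\le3}(\nu_j-\nu_k)^2-\epsilon\Big),
\]
where $\epsilon=0$ if $m_1,m_2,m_3$ have the same parity and $\epsilon=\frac12$ otherwise. Again both terms are nonnegative. They vanish exactly when $|\nu_4|=\frac14$ and all $|\nu_j-\nu_k|\le\frac12$.

Up to signs and permutations, these are the families of part 1. The converse statement follows in all three cases from $N\le N_0$, where for $d=2$ we compute $N_0$ with $e_1\pm e_2$.

\subsection{Long orbits}

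By (A1) and (A3), $\nu$ is rational and lies in one of finitely many cosets of $\Lambda$. We first bound it.

Call a point of $O$ a \emph{leaf} if it is fixed by some $g_i$. It is then fixed by $\iota_j$ and $\iota_k$ and moved by $\iota_i$. Assign to each leaf a vector $b\in B_i$ with $\mu_i=\ip b\nu$, and let $f_b$ be the number of leaves assigned to $b$. Put $L=\sum f_b$ and $f=\max f_b$. Let $\lambda$ be the largest eigenvalue of the quadratic form $\sum f_b\ip b\nu^2$. Then \eqref{count} gives
\begin{equation}\label{lower}
N(\nu,O)\ge(d-\lambda)\ip\nu\nu-\tfrac34d .
\end{equation}
We claim that $\lambda\le cd$ with an absolute constant $c<1$.

We may assume $L>0$. Then $O=\Gamma^*O$ and $d\ge5$. Join two distinct points of $O$ by an edge when some $\iota_i$ exchanges them. This graph is connected, its degrees are at most three, and the leaves have degree one. Hence $L\le d/2+1$.

Leaves assigned to the same $b\in B_i$ have the same $t_i$ and satisfy $2t_k=\omega_k-t_it_j$. So they have distinct $t_j$ and lie in distinct $g_j$-cycles. These cycles have length at least two, and by Section~\ref{ss:ell} at most one has length two. Hence $d\ge3f-1$.

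The number $\lambda$ is an eigenvalue of the matrix $(\ip b{b'}f_{b'})$, indexed by the $b$ with $f_b>0$. We have $\ip bb=2$, distinct vectors of one $B_i$ are orthogonal, and $|\ip b{b'}|=1$ otherwise. Estimating at a largest coordinate of an eigenvector gives $\lambda\le L+f$. Equality is possible only if all nonzero $f_b$ equal $f$ and the corresponding $b$ lie in different $B_i$.

For $d\ge9$ we get $\lambda\le(5d+8)/6\le\frac{53}{54}d$. For $5\le d\le8$ we have $L+f\le d$, with equality only for $(d,L,f)=(5,3,2)$, $(6,4,2)$, $(8,5,3)$. So $\lambda=d$ would require $(6,4,2)$. The graph then consists of two inner vertices $\chi$ and $\iota_k\chi$, each carrying two leaves. The leaves $\iota_i\chi$ and $\iota_i\iota_k\chi$ would be assigned to the same $b$, but they have the same $t_j$, a contradiction. Thus $\lambda<d$. Only finitely many arrays $(f_b)$ occur for $d\le8$, and the claim follows.

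By \eqref{lower}, only finitely many $\nu$ admit an omitted long orbit. Each surface other than the Cayley cubic carries finitely many long orbits. On the Cayley cubic, the smooth points with real parameters $(\varphi,\psi)$ in (A3) are unitary dihedral characters, so they lie in $K_\nu$. It remains to consider this surface with $\nu\notin\Pi$.

Suppose that infinitely many finite orbits are omitted. Then, say, the denominators of $\varphi$ are unbounded on them. One of the twists acts by $(\varphi,\psi)\mapsto(\varphi,\psi\pm2\varphi)$, so the omitted points accumulate at every point of some circle $\varphi={\rm const}$. A point of this circle with irrational $\psi$ is smooth and has an infinite orbit. It is omitted because $\Phi_\nu$ is open. This contradicts Theorem~\ref{main} and completes the proof of Theorem~\ref{thm:finite}.

\subsection{Example: a sporadic orbit}

Let $\nu=(\frac2{15},\frac8{15},\frac1{10},\frac1{10})$, which is not in $\Pi$. Then $(\omega_1,\dots,\omega_4)=(0,-1,-1,0)$, and $S_\nu$ contains the orbit
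\[
(-1,-1,-1),\quad(0,-1,-1),\quad(0,0,-1),\quad(0,-1,0),\quad(0,0,0).
\]
The only leaf is the first point. It is fixed by $g_1$ and has $\mu_1=\nu_1+\nu_2=\frac23$. Therefore
\[
N=5\cdot\frac{29}{90}-\Big(\frac49+\frac4{16}\Big)-2\Big(\frac39+\frac2{16}\Big)=0 .
\]
So the set in part 2 of Theorem~\ref{thm:finite} is not empty. If $\nu_1$ is replaced by $\frac{17}{15}$, the surface and the orbit are unchanged, $\mu_1=\frac53$, and there are exactly four Heun equations.

\appendix
\section{Results quoted from the literature}

\noindent{\bf (A1) The Fricke cubic} \cite{BG,CL,LT}. The surface $S_\nu$ is the variety of characters of quadruples with traces $a_j$. A character is singular exactly when the quadruple is reducible or some $M_j=\pm I$. The mapping classes fixing the punctures act as $\Gamma^*$, and the orientation-preserving ones as $\Gamma$. Two vectors $\nu,\nu'$ give the same $\omega_1,\dots,\omega_4$ if and only if $\nu'\in W\nu+\Lambda$, where $\Lambda=\Z^4\cup(\Z+\frac12)^4$. For $t_1\ne\pm2$ the equation of $S_\nu$ can be written as
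\begin{multline}\label{conic}
\frac{2+t_1}{4}\Big(t_2+t_3-\frac{\omega_2+\omega_3}{2+t_1}\Big)^2+\frac{2-t_1}{4}\Big(t_2-t_3-\frac{\omega_2-\omega_3}{2-t_1}\Big)^2\\
=\frac{1}{4-t_1^2}\prod_{b\in B_1}\big(t_1-2\cos2\pi\ip b\nu\big).
\end{multline}

\medskip\noindent{\bf (A2) Bounded orbits} \cite[Theorem~C]{CL}. If a $\Gamma^*$-orbit is bounded and has more than four points, then the orbit and the $\omega_i$ are real. If it is bounded and infinite, then it consists of ${\rm SU}(2)$-characters for some traces $a_j$ with the same $\omega_i$, and it is dense in the unique bounded component of the smooth real locus. By (A1), such an orbit lies in $K_\nu$.

\medskip\noindent{\bf (A3) Finite orbits} \cite[Theorem~1]{LT}. Up to permutations of the $t_i$ and sign changes of two of them, the $\Gamma^*$-orbits with two, three or four points are the following, listed with $(\omega_1,\dots,\omega_4)$:
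\begin{align*}
{\rm II}\colon\ &(t,0,0),\ (t',0,0), && t\ne t', && (t+t',0,0,tt');\\
{\rm III}\colon\ &(1,0,0),\ (1,\omega,0),\ (1,0,\omega), && \omega\ne0, && (2,\omega,\omega,1);\\
{\rm IV}\colon\ &(1,1,1),\ (\omega-2,1,1),\ (1,\omega-2,1),\ (1,1,\omega-2), && \omega\ne3, && (\omega,\omega,\omega,3\omega-4).
\end{align*}
Every longer finite orbit is one of 45 exceptional orbits, all with rational $\nu$, or lies on the Cayley cubic $(0,0,0,-4)$. The finite orbits of the Cayley cubic consist of the points $-2(\cos2\pi\varphi,\cos2\pi\psi,\cos2\pi(\varphi+\psi))$ with $\varphi,\psi\in\Q$.

\medskip\noindent{\bf (A4) Spherical metrics} \cite{MP}. Let $\theta_1,\dots,\theta_4>0$. If there are matrices $U_j\in{\rm SU}(2)$, not all commuting, with eigenvalues $e^{\pm\pi i(\theta_j-1)}$ and product $I$, then
\begin{equation}\label{MPineq}
\sum_j|\theta_j-1-m_j|>1\qquad\text{for all } m\in\Z^4\text{ with }\sum_jm_j\text{ odd}.
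\end{equation}
If \eqref{MPineq} holds and $\sum\theta_j>2$, then there is a sphere with a metric of curvature one, cone angles $2\pi\theta_j$ and non-coaxial holonomy. Non-coaxial means that the lift of the holonomy to ${\rm SU}(2)$ is nonabelian.

\medskip\noindent{\bf (A5) The tau function} \cite{Mal}, see also \cite{Bol}. Suppose that the isomonodromic family of logarithmic connections has a trivial bundle at one point of $\HH$. Then there is a holomorphic function $\tau$ on $\HH$ that vanishes exactly where the bundle is nontrivial. Elsewhere the residues, in a suitable gauge, solve the Schlesinger equations, and
\[
\dd\log\tau=\Tr(A_1A_2)\,\frac{\dd x}{x}+\Tr(A_2A_3)\,\frac{\dd x}{x-1}.
\]
Our $\tau_\nu$ is $x^{\nu_1^2+\nu_2^2}(x-1)^{\nu_2^2+\nu_3^2}\tau$.

\medskip\noindent{\bf (A6) Okamoto's symmetry} \cite{Ok}. The group $W$ is generated by the sign changes and the reflection $\nu_j\mapsto\nu_j-\frac12\sum_k\nu_k$. For generic data, this reflection lifts to a transformation of isomonodromic families \eqref{system} that preserves $H_1,H_2,H_3$ \cite{Bo} and $t_1,t_2,t_3$ \cite{IIS1}.

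\end{document}
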